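\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\crb}{\mathcal{V}}
\newcommand{\bcrb}{\overline{\mathcal{V}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oc}{\mathcal{O}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{sing\,supp}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\title{A maximum principle for the singularities of CR diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singular support of a $C^1$ CR diffeomorphism, or of an infinitesimal CR automorphism with distributional coefficients, obeys the local maximum principle for plurisubharmonic functions, provided that the diffeomorphism or automorphism extends microlocally. The CR structure is smooth, of any codimension, and subject to no nondegeneracy or finite type condition. As an application, $C^1$ CR diffeomorphisms are smooth at all minimal points of hypersurfaces in $\C^2$, and everywhere on compact minimal CR submanifolds of $\C^N$. An example in $\C^3$ shows that, unlike in the real-analytic case, the absence of complex curves does not imply regularity.
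\end{abstract}
\maketitle

\section{Introduction and statement of results}\label{sec:intro}

For real-analytic hypersurfaces, the regularity of CR maps is governed by complex curves. After the work of Baouendi, Jacobowitz and Treves \cite{BJT} on essentially finite manifolds, Diederich and Pinchuk \cite{DP} proved that a continuous CR map between real-analytic hypersurfaces of $\C^N$ containing no complex curves extends holomorphically.

In the smooth category, the theorems of Fefferman \cite{Fe} and Nirenberg, Webster and Yang \cite{NWY} on strictly pseudoconvex hypersurfaces were extended to pseudoconvex hypersurfaces of finite type by Bell and Catlin \cite{BC}, and to finitely nondegenerate manifolds by Lamel \cite{La}. Abstract CR manifolds are admitted in the work of Kim and Zaitsev \cite{KZ}, Berhanu and Xiao \cite{BX}, and Lamel and Mir \cite{LM}. Our starting point is the paper of F\"urd\"os and Lamel \cite{FL}. They attach to an abstract CR structure an ideal of multipliers which turn microlocally extendable infinitesimal automorphisms into smooth vector fields. Dividing by a multiplier which vanishes to finite order along a hypersurface, they obtain regularity at certain points of infinite type.

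These results either impose a condition on the Taylor series of the structure at a point, or give regularity on a dense open set only. They do not decide what happens where the Levi form vanishes to infinite order. Some such points of pseudoconvex hypersurfaces can be reached by estimates for $\bar\partial$, such as those of Kohn \cite{Ko02}. For biholomorphisms of bounded domains there are also global theorems, going back to Lempert \cite{Le}, which upgrade weak boundary regularity to smoothness. We know of no general local statement.

In this paper we prove such a statement. Let $(M,\crb)$ be a smooth abstract CR manifold of CR dimension $n\ge1$ and CR codimension $d\ge 1$, and put $N=n+d$. We call $M$ \emph{pseudoconvex} if $d=1$ and, near each point, the Levi form is positive semidefinite for a suitable choice of sign. We need two further notions.

\begin{definition}\label{def:ext}
A vector-valued distribution $u$ on $M$ \emph{extends microlocally at} $p$ if $\WF(u)\cap T_p^*M$ contains no pair of opposite covectors. Here $\WF(u)$ is the union of the wave front sets of the components of $u$.
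\end{definition}

This is implied by the microlocal extension to a wedge considered in \cite{FL}. By Tumanov's theorem it holds automatically for CR distributions at the minimal points of an embedded CR manifold.

The \emph{Levi kernel} $\K_p$ consists of the $Z\in\bcrb_p$ such that $[L,Z]_p\in\crb_p\oplus\bcrb_p$ for all sections $L$ of $\crb$, where $Z$ is extended to a section of $\bcrb$. For $Z\in\K_p$ let $Z'$ be the $\bcrb$-component of $[\bar Z,Z]_p$. For a real function $\phi$ we put
\[ H\phi(Z)=\real\,(\bar ZZ\phi-Z'\phi)(p). \]
If $M$ is embedded, this is the complex Hessian of any extension of $\phi$ in the direction $Z$.

\begin{definition}\label{def:max}
A closed set $S\subset M$ is a \emph{maximum set} if, whenever $\phi$ is smooth near $p\in S$ and $\phi|_S$ has a local maximum at $p$, there is a nonzero $Z\in\K_p$ with $H\phi(Z)\le0$.
\end{definition}

Taking $\phi=0$, we see that a maximum set consists of Levi degenerate points. If $M$ is embedded, no smooth strictly plurisubharmonic function has a local maximum on $S$, so $S$ is a local maximum set in the sense of S\l odkowski \cite{Sl}. The empty set is a maximum set. Our main results are the following.

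\begin{theorem}\label{thm:inf}
Let $M$ be a smooth abstract CR manifold and $X$ an infinitesimal CR automorphism of $M$ with distributional coefficients. Assume that $X$ extends microlocally at every point, or that $M$ is pseudoconvex. Then $\sing X$ is a maximum set.
\end{theorem}

\begin{theorem}\label{thm:map}
Let $M$ be a smooth abstract CR manifold, $M'\subset\C^N$ a smooth generic submanifold, and $f\colon M\to M'$ a CR diffeomorphism of class $C^1$. Assume that $f$ extends microlocally at every point, or that $M$ is pseudoconvex. Then $\sing f$ is a maximum set.
\end{theorem}

Thus singularities can never be isolated, however degenerate the structure is. When the Levi kernel is small, they propagate along complex curves.

\begin{corollary}\label{cor:curves}
In the situation of Theorem \ref{thm:inf} or \ref{thm:map}, assume that $n=1$, or that $M$ is pseudoconvex and $\dim\K_p\le1$ for all $p$. Then the singular support is a union of complex curves.
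\end{corollary}

The singular infinitesimal automorphisms in \cite{FL} are indeed singular along a complex curve. For embedded manifolds we obtain regularity theorems with no hypothesis of finite type.

\begin{corollary}\label{cor:emb}
Let $M$ and $M'$ be smooth CR submanifolds of complex Euclidean spaces. Let $u$ be a $C^1$ CR diffeomorphism $M\to M'$, or an infinitesimal CR automorphism of $M$ with distributional coefficients.
\begin{enumerate}
\item[(a)] If $M$ has CR dimension one, for instance if $M$ is a hypersurface in $\C^2$, then $u$ is smooth near every minimal point of $M$.
\item[(b)] If the set $\{q\colon\K_q\ne0\}$ has two-dimensional Hausdorff measure zero, then $u$ is smooth near every minimal point of $M$.
\item[(c)] If $M$ is compact and minimal at every point, then $u$ is smooth.
\end{enumerate}
\end{corollary}

A hypersurface in $\C^2$ is minimal at $p$ exactly when it contains no complex curve through $p$. So (a) is a smooth counterpart, for diffeomorphisms in $\C^2$, of the theorem of Diederich and Pinchuk. In $\C^3$ this counterpart is false. In particular, maximum sets cannot be replaced by unions of complex curves in Theorems \ref{thm:inf} and \ref{thm:map}, and the bound on $\dim\K_p$ in Corollary \ref{cor:curves} is sharp.

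\begin{theorem}\label{thm:ex}
For every $k\ge1$ there are smooth pseudoconvex hypersurfaces $M,M'\subset\C^3$ which contain no complex curves, a CR diffeomorphism $M\to M'$ of class $C^k$ which is not smooth, and an infinitesimal CR automorphism of $M'$ of class $C^k$ which is not smooth.
\end{theorem}

Our proof of Theorem \ref{thm:map} uses both the $C^1$ hypothesis and the embedding of the target. We do not know whether they can be removed.

The proofs begin with the reflection argument of \cite{FL}, which shows that the high frequency part of $X$ is almost complex tangential. A Carleman estimate then shows that a complex tangential holomorphic vector field cannot concentrate at a peak of a plurisubharmonic weight. The identity behind this estimate is that of Morrey, Kohn and H\"ormander \cite{Ho65}, applied to vector fields instead of forms. The use of a large weight to absorb commutators is due to Kohn \cite{Ko73}, and orders of regularity which vary with the point are familiar from the propagation of singularities \cite{DH}. For maps we use the paralinearization of Bony and Meyer \cite{Bo81,Me}. The example is built on a variant of Wermer's set without analytic structure \cite{We}; such sets were placed in pseudoconvex boundaries by Sibony \cite{Si}.

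Section \ref{sec:prelim} fixes the notation. Section \ref{sec:micro} contains the microlocal tools and Section \ref{sec:carleman} the Carleman estimate. Theorems \ref{thm:inf} and \ref{thm:map} are proved in Section \ref{sec:proof}, and the corollaries in Section \ref{sec:further}. The example is constructed in Section \ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

For background on CR manifolds we refer to \cite{BER,BCH}. We work in coordinates $x\in\R^\ell$, $\ell=2n+d$. Choose a frame $L_1,\dots,L_n$ of $\crb$ and put $Z_a=\bar L_a$. Complete these fields to a frame of $\C TM$ by real vector fields $T_1,\dots,T_d$. A section
\[ Y=\sum_aY_aZ_a+\sum_\nu V_\nu T_\nu \]
of $\C TM/\crb$ is identified with the column of its $N$ components. We write $\Theta Y=(V_1,\dots,V_d)$, so that $\Theta$ is a constant matrix. Since $\crb$ is involutive, the operators
\[ D_bY=[L_b,Y] \bmod \crb \]
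are well defined. In components, $D_b=L_b+C_b$ with smooth matrices $C_b$.

An \emph{infinitesimal CR automorphism with distributional coefficients} is a distributional section $X$ of $\C TM/\crb$ such that
\begin{equation}\label{e:inf}
D_bX=0\quad(1\le b\le n),\qquad \Theta X\text{ is real}.
\end{equation}
This is the definition of \cite{FL} written in a frame. Such an $X$ is induced by a unique real vector field, which has the same singular support. The set $\WF(X)$ always refers to the $N$ components above.

Write
\[ [L_b,Z_a]=\sum_\nu h^\nu_{ba}T_\nu+\sum_e c^e_{ba}Z_e \mod \crb, \]
and put
\[ W_{b\nu}=W_{b\nu}(Y)=\sum_ah^\nu_{ba}Y_a,\qquad \phi_{ba}=L_bZ_a\phi-\sum_ec^e_{ba}Z_e\phi. \]
Then $Z=\sum Y_aZ_a$ lies in $\K_p$ if and only if all $W_{b\nu}$ vanish at $p$. In that case $H\phi(Z)=\real\sum\phi_{ba}Y_a\bar Y_b$. Moreover, for suitable smooth functions $e^\mu_{b\nu}$,
\begin{equation}\label{e:normal}
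(\Theta D_bY)_\nu=L_bV_\nu+W_{b\nu}+\sum_\mu e^\mu_{b\nu}V_\mu .
\end{equation}

We use two known facts. First, if $L_bu+C_bu=0$ for all $b$, with any smooth matrices $C_b$, then $\WF(u)$ lies in the characteristic bundle $T^0M$, by microlocal ellipticity. Second, let $M\subset\C^N$ be smooth, generic, and minimal at $p$. Then any finitely many CR distributions defined near $p$ are boundary values of holomorphic functions in a common wedge with edge $M$ (Tumanov \cite{Tu}; see \cite[Chapters VII and VIII]{BER}). Their wave front sets at $p$ therefore lie in the polar of an open cone \cite[Chapter V]{BCH}, and so the vector which they form extends microlocally at $p$. This applies to the components of a CR map and to the components $dz_a(X)$ of an infinitesimal automorphism.

Finally, wave front sets are closed. Hence, if $u$ extends microlocally at $0$, there are a ball $B$ around $0$ and a closed cone $\Gamma\subset\R^\ell\setminus\{0\}$ with
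\begin{equation}\label{e:cone}
\WF(u)|_{\bar B}\subset\bar B\times\Gamma,\qquad\Gamma\cap(-\Gamma)=\emptyset .
\end{equation}

\section{Microlocal analysis with weights of variable order}\label{sec:micro}

In this section $B\subset\R^\ell$ is a ball centred at $0$, $\phi$ is real and smooth near $\bar B$, and $u\in H^s(\R^\ell)$ is vector-valued. We assume that
\begin{equation}\label{e:peak}
\phi(0)=0,\qquad \phi<0\ \text{ on }(\sing u\cap\bar B)\setminus\{0\}.
\end{equation}
Let $B'$ be the concentric ball of half the radius. Choose $\chi,\chi_1\in C_c^\infty(B)$ with values in $[0,1]$ such that $\chi=1$ on $B'$ and $\chi_1=1$ on $\supp\chi$. Choose $\eta>0$ with $\phi\le-2\eta$ on $\sing u\cap(\bar B\setminus B')$.

Let $\beta\in C_c^\infty(\R^\ell)$ be real, radial and equal to $1$ near $0$. Put $S_j=\beta(2^{-j}D)$, $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$. The letter $m$ always denotes a function in $C_c^\infty(\R^\ell\setminus\{0\})$, and $m_j=m(2^{-j}D)$. For $j\ge1$, $\Delta_j$ is of this form.

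Given $A\ge1$ and an integer $J\geq 1$, we put $j_*=\min(j,J)$, $\psi=A\chi_1\max(\phi+\eta,0)$, and
\[ w_j=2^{js+j_*\psi},\qquad v_j=2^{js+j_*A(\phi+\eta)},\qquad\lambda_j=Aj_*\log2,\qquad \|u\|_*=\sup_j\|w_j\Delta_ju\|_{L^2(\R^\ell)}. \]
The truncation at $J$ makes $\|u\|_*$ finite. \emph{Constants may depend on $A$ and $u$, but never on $j$ or $J$.} Note that $v_j$ is a constant multiple of $e^{\lambda_j\phi}$, and that
\begin{equation}\label{e:vw}
v_j\le w_j\le v_j+2^{js}\quad\text{on }\supp\chi .
\end{equation}

With $\kappa=\sup\psi$ we have
\begin{gather}
2^{(j-i)s}w_i\le w_j\le2^{(j-i)(s+\kappa)}w_i\quad(i\le j),\label{e:w1}\\
w_j(x)\le C(1+2^j|x-y|)^{2\kappa}w_j(y).\label{e:w2}
\end{gather}
For \eqref{e:w2}, use that $\psi$ is Lipschitz if $|x-y|\le2^{-j/2}$, and that $0\le\psi\le\kappa$ otherwise. We call a sequence of kernels \emph{admissible} if it is bounded by $C_K2^{j\ell}(1+2^j|x-y|)^{-K}$ for every $K$. By \eqref{e:w2}, admissible kernels act uniformly boundedly for the norms $\|w_j\,\cdot\,\|_{L^2}$.

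We say that a sequence $(g_j)$ of $C^1$ functions belongs to $\Oc(r)$ if, for large $j$,
\[ \|w_jg_j\|_{L^2(\supp\chi)}+2^{-j}\|w_j\nabla g_j\|_{L^2(\supp\chi)}\le C2^{rj}(1+\|u\|_*). \]
It is \emph{negligible} if its $C^1$ norm on $\supp\chi$ is $O(2^{-jK})$ for every $K$. Negligible sequences belong to every $\Oc(r)$. The sequence $m_jg$ is negligible whenever $\WF(g)$ misses $\supp\chi\times\R_+\supp m$.

\begin{lemma}\label{lem:comm}
Let $b$ and the coefficients of the vector field $L$ be in $C_c^\infty(\R^\ell)$. Then $m_ju\in\Oc(0)$ and $[b,m_j]u\in\Oc(-1)$. Modulo $\Oc(-1)$, the sequence $[L,\Delta_j]u$ is a finite sum of terms of the form $b\,m_ju$, for various $b$ and $m$.
\end{lemma}

\begin{proof}
The kernel $k_j(x-y)$ of $m_j$ is admissible, $m_j\Delta_i=0$ unless $|i-j|\le C$, and $\partial_am_j=2^j(i\xi_am)_j$. With \eqref{e:w1} this gives the first assertion.

Choose $\tilde m\in C_c^\infty(\R^\ell\setminus\{0\})$ equal to $1$ near $\supp m$. Since $\hat b$ decreases rapidly, $[b,m_j](1-\tilde m_j)g$ is negligible for $g$ in any Sobolev space. The kernel $(b(x)-b(y))k_j(x-y)$ of $[b,m_j]$ is $2^{-j}$ times an admissible one, and its $x$-derivatives are admissible. Applying it to $\tilde m_ju$ gives the second assertion.

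Now let $L=\sum b_a\partial_a$, and choose $\tilde m$ as above for $m_j=\Delta_j$. Up to a negligible term,
\[ [L,\Delta_j]u=\sum_a2^j[b_a,\Delta_j](i\xi_a\tilde m)_ju. \]
Expand $b_a(x)-b_a(y)=\nabla b_a(x)\cdot(x-y)+O(|x-y|^2)$ in the kernel. The linear term produces terms $b\,m_ju$, because $2^j(x-y)k_j(x-y)$ is the kernel of $(i\nabla m)_j$. The remainder gains one more factor $2^{-j}$ and so contributes to $\Oc(-1)$.
\end{proof}

The next lemma is a weighted form of the Bony--Meyer paralinearization.

\begin{lemma}\label{lem:para}
Let $u\colon\R^\ell\to\C^N$ be Lipschitz with compact support, let $s=1/2$, and let $F\in C_c^\infty(\C^N)$. Then, for large $j$,
\[ \bigl\|w_j\bigl(m_jF(u)-F_z(u)\,m_ju-F_{\bar z}(u)\,m_j\bar u\bigr)\bigr\|_{L^2(\supp\chi)}\le C2^{-j}(1+\|u\|_*). \]
\end{lemma}

\begin{proof}
Regard $u$ as $\R^{2N}$-valued. We have
\[ F(u)=F(S_0u)+\sum_{i\ge1}M_i\,\Delta_iu,\qquad M_i=\int_0^1dF(S_{i-1}u+t\Delta_iu)\,dt. \]
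Since $u$ is Lipschitz,
\[ |M_i(y)-dF(u(x))|\le C(2^{-i}+|x-y|),\qquad|\partial^\gamma M_i|\le C_\gamma2^{i(|\gamma|-1)}\quad(\gamma\ne0). \]
The sequence $m_jF(S_0u)$ is negligible, and $m_jS_0=0$ for large $j$. So it remains to estimate $\sum_{i\ge1}I_{ij}$, where
\[ I_{ij}(x)=\int k_j(x-y)\bigl(M_i(y)-dF(u(x))\bigr)\Delta_iu(y)\,dy . \]
For $i\ge j$, \eqref{e:w1} and \eqref{e:w2} give
\[ \|w_jI_{ij}\|_{L^2}\le C2^{-j}\|w_j\Delta_iu\|_{L^2}\le C2^{-j}2^{-(i-j)/2}\|u\|_* . \]
Let $i<j$. Since $m$ vanishes near $0$, we can write $k_j=2^{-jK}\sum_{|\alpha|=K}\partial^\alpha k_j^\alpha$ with admissible $k^\alpha_j$, for any $K$. We integrate by parts and use $\|w_i\partial^\gamma\Delta_iu\|_{L^2}\le C2^{i|\gamma|}\|u\|_*$. This gives
\[ \|w_jI_{ij}\|_{L^2}\le C2^{-jK}2^{i(K-1)}2^{(j-i)(1/2+\kappa)}\|u\|_*=C2^{-j}2^{-(j-i)(K-3/2-\kappa)}\|u\|_* . \]
Take $K>\kappa+2$ and sum over $i$.
\end{proof}

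The last lemma of this section shows that a logarithmic gain suffices for smoothness.

\begin{lemma}\label{lem:absorb}
Suppose that for every $A\geq1$ there are $C$ and $j_0$ such that
\begin{equation}\label{e:gain}
\lambda_j^{1/2}\|v_j\chi\Delta_ju\|_{L^2}\le C(1+\|u\|_*)\qquad\text{for all }j,J\ge j_0.
\end{equation}
Then $u$ is smooth near $0$.
\end{lemma}

\begin{proof}
The compact set $\supp\psi\setminus B'$ misses $\sing u$, so $\Delta_ju$ is $O(2^{-jK})$ there for every $K$. Outside $\supp\psi$ we have $w_j=2^{js}$. Hence $\|w_j\Delta_ju\|_{L^2(\R^\ell\setminus B')}\le C$. On $B'$ we use \eqref{e:vw} and \eqref{e:gain}. Altogether,
\[ \|w_j\Delta_ju\|_{L^2}\le C+C\lambda_j^{-1/2}(1+\|u\|_*)\qquad(j,J\ge j_0). \]
Fix $j_1\geq j_0$ so large that $C\lambda_j^{-1/2}\le1/2$ for $j,J\ge j_1$. The terms with $j<j_1$ are bounded independently of $J$. Since $\|u\|_*$ is finite, it is therefore bounded independently of $J\ge j_1$.

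Let $J\to\infty$. On the neighbourhood $U=\{x\in B'\colon\phi(x)>-\eta/2\}$ of $0$ we obtain
\[ \|\partial^\gamma\Delta_ju\|_{L^2(U)}\le C2^{j(|\gamma|-s-A\eta/2)}. \]
As $A$ is arbitrary and $U$ does not depend on $A$, $u$ is smooth on $U$.
\end{proof}

\section{A Carleman estimate}\label{sec:carleman}

In this section $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(e^{2\lambda\phi}dx)$, and all functions are smooth with compact support in a small ball around $0$. Put
\[ \delta_a=Z_a+2\lambda Z_a\phi+\operatorname{div}Z_a,\qquad\text{so that}\qquad\langle\delta_ag,g'\rangle=-\langle g,L_ag'\rangle . \]
A direct computation gives
\[ [L_b,\delta_a]=\sum_\nu h^\nu_{ba}T_\nu+2\lambda\phi_{ba}+\sum_ec^e_{ba}\delta_e+\sum_e\tilde c^e_{ba}L_e+\tilde c_{ba}, \]
where the functions $\tilde c$ do not depend on $\lambda$. We insert this in
\[ \langle\delta_ag,\delta_bg'\rangle=-\langle[L_b,\delta_a]g,g'\rangle+\langle L_bg,L_ag'\rangle \]
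and integrate the terms with $\delta_e$ by parts. Writing $\|g\|_L=\|g\|+\sum\|L_eg\|$, we obtain
\begin{equation}\label{e:basic}
\Bigl|\langle\delta_ag,\delta_bg'\rangle+\Bigl\langle\Bigl(\sum_\nu h^\nu_{ba}T_\nu+2\lambda\phi_{ba}\Bigr)g,g'\Bigr\rangle\Bigr|\le C\|g\|_L\|g'\|_L ,
\end{equation}
with $C$ independent of $\lambda$.

\begin{proposition}\label{prop:carleman}
Assume that $H\phi>0$ on $\K_0\setminus\{0\}$. Then there are a ball $B$ around $0$ and a constant $C$ with the following property. Let $1\le\lambda\le\tau^{1/2}$, let $Y\in C_c^\infty(B,\C^N)$, and put
\[ Q=\|Y\|+\tau^{-1}\|\nabla Y\|+\tau\|\Theta Y\|+\|\nabla\Theta Y\|+\sum_b\bigl(\|D_bY\|+\tau\|\Theta D_bY\|+\|\nabla\Theta D_bY\|\bigr). \]
Then $\lambda\|Y\|^2\le CQ^2$.
\end{proposition}

\begin{proof}
Write $V=\Theta Y$ and $W=(W_{b\nu})$. By the hypothesis and by continuity there are $c>0$ and a ball $B$ on which
\begin{equation}\label{e:pos}
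c|Y|^2\le\real\sum\phi_{ba}Y_a\bar Y_b+C|W|^2+C|V|^2 .
\end{equation}
Note that $\|Y\|_L\le CQ$ and $\lambda\|V\|^2\le Q^2$. It suffices to bound the integrals of the first two terms on the right by $CQ^2/\lambda$.

We begin with $W$. Estimate \eqref{e:basic} with $a=b$ and $g=g'=W_{b\nu}$ gives $\|\delta_bW_{b\nu}\|^2\le C\tau Q^2$. We take the scalar product of \eqref{e:normal} with $W_{b\nu}$ and integrate the term $L_bV_\nu$ by parts:
\[ \|W_{b\nu}\|^2\le C(\|\Theta D_bY\|+\|V\|)\|W_{b\nu}\|+\|V\|\,\|\delta_bW_{b\nu}\|\le C\tau^{-1/2}Q^2 . \]
Hence $\lambda\|W\|^2\le CQ^2$.

Now put $\sigma=\sum_a\delta_aY_a$. Apply \eqref{e:basic} with $g=Y_a$ and $g'=Y_b$, and sum over $a,b$. This gives
\begin{equation}\label{e:sum}
\|\sigma\|^2+2\lambda\sum_{a,b}\langle\phi_{ba}Y_a,Y_b\rangle+\sum_{b,\nu}\langle T_\nu W_{b\nu},Y_b\rangle=O(Q^2).
\end{equation}
By \eqref{e:normal}, $T_\nu W_{b\nu}+L_bT_\nu V_\nu$ is a combination of $T_\nu(\Theta D_bY)_\nu$, $V$ and $\nabla V$ with bounded coefficients. Its norm is thus at most $CQ$. Therefore the last sum in \eqref{e:sum} equals
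\[ -\sum_{b,\nu}\langle L_bT_\nu V_\nu,Y_b\rangle+O(Q^2)=\Bigl\langle\sum_\nu T_\nu V_\nu,\sigma\Bigr\rangle+O(Q^2), \]
which is at most $\|\sigma\|^2+CQ^2$ in modulus. Taking real parts in \eqref{e:sum} yields $\lambda\real\sum\langle\phi_{ba}Y_a,Y_b\rangle\le CQ^2$.
\end{proof}

\section{Proof of Theorems \ref{thm:inf} and \ref{thm:map}}\label{sec:proof}

Let $u$ stand for $X$ or $f$. Suppose that $\phi$ has a local maximum on $\sing u$ at a point $p\in\sing u$, and that $H\phi>0$ on $\K_p\setminus\{0\}$. We show that $u$ is smooth near $p$, which is a contradiction.

We may assume that $p=0$ and $\phi(0)=0$. After subtracting a small multiple of $|x|^2$ from $\phi$, we may assume that \eqref{e:peak} holds for all small balls $B$. We take $B$ as small as needed below, and cut off $u$ and all coefficients outside a neighbourhood of $\bar B$. For $f$ we take $s=1/2$, and for $X$ any $s$ with $X\in H^s$.

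Suppose that $(Y^j)$ is a sequence of smooth sections supported in $\supp\chi$ such that, for large $j$ and all $b$,
\begin{equation}\label{e:goal}
|Y^j|\ge c|\chi\Delta_ju|,\qquad Y^j,\ D_bY^j\in\Oc(0),\qquad\Theta Y^j,\ \Theta D_bY^j\in\Oc(-1).
\end{equation}
We apply Proposition \ref{prop:carleman} with $\tau=2^j$ and $\lambda=\lambda_j$, which is allowed for large $j$ and $J$. Since $v_j$ is a multiple of $e^{\lambda_j\phi}$ and $v_j\le w_j$ on $\supp\chi$, we obtain \eqref{e:gain}. Lemma \ref{lem:absorb} then finishes the proof.

We first construct $Y^j$ under the assumption that $u$ extends microlocally at $0$, so that \eqref{e:cone} holds. Afterwards we show that this assumption is satisfied if $M$ is pseudoconvex.

\subsection*{Infinitesimal automorphisms}
The distribution $\Theta X$ is real, so its wave front set is symmetric. By \eqref{e:cone} it is smooth on $B$. By \eqref{e:inf}, $\Theta C_bX=-L_b\Theta X$ is smooth on $B$ as well.

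Put $Y^j=\chi\Delta_jX$. Then $\Theta Y^j$ is negligible. Since $\Delta_jD_bX$ is negligible, Lemma \ref{lem:comm} shows that $Y^j$ and $D_bY^j$ lie in $\Oc(0)$. Finally,
\[ \Theta D_bY^j=L_b\Theta Y^j+\chi\Delta_j(\Theta C_bX)+\chi[\Theta C_b,\Delta_j]X\in\Oc(-1). \]
This proves \eqref{e:goal}.

\subsection*{Diffeomorphisms}
Let $\rho=(\rho^1,\dots,\rho^d)$ be a real defining function of $M'$ near $f(0)$, extended with compact support. Let $P=\rho_z(u)$. On $B$ this is a $d\times N$ matrix of class $C^1$ and of rank $d$. We claim that, for every $m$,
\begin{equation}\label{e:refl}
P\,m_ju\in\Oc(-1).
\end{equation}
By \eqref{e:cone} we can write $m=m^++m^-$, where $\supp m^+$ misses $-\Gamma$ and $\supp m^-$ misses $\Gamma$. Then $m_j^-u$ and $m^+_j\bar u$ are negligible. So is $m_j^+\rho(u)$, because $\rho(u)=0$ on $B$. Lemma \ref{lem:para}, applied to $\rho$ and $m^+$, now gives the $L^2$ bound in \eqref{e:refl}. The bound for the gradient follows from
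\[ \partial_a(P\,m_ju)=(\partial_aP)\,m_ju+2^jP\,(i\xi_am)_ju . \]

Let $\mathcal J$ be the $N\times N$ matrix with columns $Z_af$ and $T_\nu f$, so that $\mathcal JY=Yf$. It is continuous. It is invertible, since $f$ is a CR diffeomorphism and $M'$ is generic. For each field $E$ of the frame we have $L_b(Ef)=[L_b,E]f$, that is, $L_b\mathcal J=\mathcal JC_b$ in the sense of distributions. By mollification and Friedrichs' lemma, the continuous matrix $G=\mathcal J^{-1}$ satisfies
\[ D_bG=L_bG+C_bG=0. \]
Applying $Z_a$ to $\rho(f)=0$ gives $P\,Z_af=0$. Thus $P\mathcal J=\Lambda\Theta$ with a continuous $d\times d$ matrix $\Lambda$, which is invertible because $P\mathcal J$ has rank $d$. Hence
\begin{equation}\label{e:conormal}
\Theta G=\Lambda^{-1}P .
\end{equation}

Let $R_j$ be convolution with $2^{j\ell}\zeta(2^jx)$, where $\zeta\in C_c^\infty$ has integral one, and put $G_j=R_jG$. Call a sequence $(E_j)$ of matrices \emph{tame} if $|E_j|+2^{-j}|\nabla E_j|\le C$ on $\supp\chi$. Multiplication by a tame sequence preserves each class $\Oc(r)$.

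Let $\mathcal T_j$ be one of the operators $R_j$, $[L_b,R_j]$ or $2^j[C_b,R_j]$. Its kernel is supported in $|x-y|\le C2^{-j}$, is bounded by $C2^{j\ell}$, and has $x$-derivatives bounded by $C2^{j(\ell+1)}$. Therefore $\mathcal T_jg$ is tame for bounded $g$. Since $P$ is of class $C^1$, so is $2^j\bigl(\mathcal T_j(gP)-(\mathcal T_jg)P\bigr)$.

Now $D_bG_j=[L_b,R_j]G+[C_b,R_j]G$. It follows that $G_j$ and $D_bG_j$ are tame. By \eqref{e:conormal}, both $\Theta G_j$ and $\Theta D_bG_j$ have the form
\begin{equation}\label{e:form}
E_jP+2^{-j}E_j',\qquad E_j,\ E_j'\text{ tame}.
\end{equation}

Put $Y^j=\chi G_j\Delta_ju$. Since $G_j\to G$ uniformly on $\supp\chi$, the first condition in \eqref{e:goal} holds for large $j$. We have
\[ D_bY^j=(L_b\chi)G_j\Delta_ju+\chi(D_bG_j)\Delta_ju+\chi G_jL_b\Delta_ju, \]
and $\Delta_jL_bu$ is negligible. By Lemma \ref{lem:comm}, each of $Y^j$ and $D_bY^j$ is, modulo $\Oc(-1)$, a finite sum of terms $g\,G_j\,m_ju$ and $g\,(D_bG_j)\,m_ju$ with smooth scalar functions $g$. These terms lie in $\Oc(0)$. By \eqref{e:form} and \eqref{e:refl}, their images under $\Theta$ lie in $\Oc(-1)$. This proves \eqref{e:goal}.

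\subsection*{The pseudoconvex case}
Let $M$ be pseudoconvex. In both theorems $u$ solves a system $L_bu+C_bu=0$ on $B$, with $C_b=0$ in the case of $f$. We show that $u$ extends microlocally at $0$.

Choose the frame so that $Z_1(0)\in\K_0$ if $\K_0\ne0$. Choose the sign of $T=T_1$ so that $h^1_{11}=ig$ with $g\ge0$, and choose coordinates in which $T=\partial/\partial x_\ell$. If $\K_0\neq0$, then $\real\phi_{11}(0)>0$. If $\K_0=0$, then $g(0)>0$. In either case there are $C_0,c>0$ such that, for $B$ small,
\begin{equation}\label{e:pos2}
\real\phi_{11}+C_0g\ge c\quad\text{on }B .
\end{equation}

Let $\theta$ span $T^0_0M$, with $\theta(T)=1$. Let $\Pi(\xi)$ be a symbol of order $0$ which is supported in a cone $\{\xi_\ell\le-c|\xi|\}$ and equals $1$ for large $\xi$ in a conic neighbourhood of $-\theta$. Put $u^-=\Pi(D)u$. Since $\WF(u)\subset T^0M$ over $B$, the distributions $L_bu^-+C_bu^-$ are smooth on $B$ if $B$ is small. Moreover, $\sing u^-\subset\sing u$.

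We apply Section \ref{sec:micro} to $u^-$ and put $y_j=v_j\chi\Delta_ju^-$. Use \eqref{e:basic} with $a=b=1$, $\lambda=\lambda_j$, and both functions equal to a component of $\chi\Delta_ju^-$. By Lemma \ref{lem:comm}, and since $ig\lambda_j(T\phi)|y_j|^2$ is purely imaginary, we obtain
\begin{equation}\label{e:neg}
\real\int g\,(iTy_j)\cdot\bar y_j\,dx+2\lambda_j\int\real\phi_{11}\,|y_j|^2dx\le C(1+\|u^-\|_*)^2 .
\end{equation}

Choose $m\ge0$ with support in $\{\xi_\ell<0\}$, equal to $1$ near a compact set $\Sigma$ such that the Fourier transform of $\Delta_ju^-$ is supported in $2^j\Sigma$ for $j\geq1$. We have $|\partial^\gamma(\chi v_j)|\le C_\gamma j^{|\gamma|}2^{Cj}$, with $C$ independent of $\gamma$. Hence $(1-m_j)y_j$ is $O(2^{-jK})$ in $H^1$ for every $K$.

For large $j$, the symbols
\[ \chi_1(x)g(x)\,(-\xi_\ell-2C_0\lambda_j)\,m(2^{-j}\xi) \]
are nonnegative and bounded in $S^1_{1,0}$. The sharp G\aa rding inequality \cite[Theorem 18.1.14]{Ho} therefore gives
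\[ \real\int g\,(iTy_j)\cdot\bar y_j\,dx\ge2C_0\lambda_j\int g|y_j|^2dx-C(1+\|u^-\|_*)^2 . \]
Together with \eqref{e:pos2} and \eqref{e:neg}, this is \eqref{e:gain} for $u^-$. By Lemma \ref{lem:absorb}, $u^-$ is smooth near $0$, so $(0,-\theta)\notin\WF(u)$. Thus $u$ extends microlocally at $0$, and both theorems are proved. \qed

\section{Proof of the further statements in Section \ref{sec:intro}}\label{sec:further}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
Let $S$ be the singular support and $p\in S$. Then $\dim\K_p=1$. Choose $n-1$ of the linear forms $W_{b\nu}$ which are independent at $p$, and let $Z$ be a smooth generator of their common kernel in $\bcrb$ near $p$. For $q\in S$ near $p$ we have $0\neq\K_q\subset\C Z_q$, so $\K_q=\C Z_q$. Put $L=\bar Z$.

If $\phi|_S$ has a local maximum at $q$, then so does $e^{t\phi}|_S$ for all $t>0$. Hence $tH\phi(Z)+t^2|Z\phi|^2\le0$ at $q$, which forces $Z\phi(q)=0$. Taking $\phi=-|x-x_0|^2$, we see that $\real Z$ and $\imag Z$ are orthogonal to every exterior normal of $S$. By Bony's theorem \cite{Bo69}, $S$ is invariant under the local flows of these two vector fields.

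We claim that $[L,Z]$ lies in the span of $Z$ and $L$ at each $q\in S$ near $p$. For $n=1$ this is just the statement $Z_q\in\K_q$. In the pseudoconvex case let $\theta$ be the real characteristic form with $\theta(T_1)=1$, and write $[L,Z]=Z'-\bar Z'+gT_1$ with $Z'$ a section of $\bcrb$. The function $-ig$ has constant sign and vanishes on $S$, so $g$ and $dg$ vanish at $q$. By the Jacobi identity we get, at $q$,
\[ \theta([L_b,Z'])=\theta([L_b,[L,Z]])=\theta([[L_b,L],Z])+\theta([L,[L_b,Z]]). \]
The first term on the right vanishes because $Z_q\in\K_q$. For the same reason, and since $\theta([L_b,Z])(q)=0$, the second term equals $L\bigl(\theta([L_b,Z])\bigr)$. This is zero, as $\theta([L_b,Z])$ vanishes on the invariant set $S$. Hence $Z'_q\in\K_q=\C Z_q$, which proves the claim.

The orbit of $p$ under $\real Z$ and $\imag Z$ is an immersed submanifold \cite{Su} contained in $S$. On it these two fields span an involutive distribution. The leaf through $p$ is a complex curve in $S$.
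\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:emb}]
Locally, linear projections identify $M$ and $M'$ with generic submanifolds of $\C^N$. If $M$ is minimal at $p$, then $u$ extends microlocally at $p$ by Section \ref{sec:prelim}, and hence at all nearby points. So $S=\sing u$ is a maximum set near $p$.

(a) If $n=1$, minimality at $p$ excludes a complex curve through $p$. By Corollary \ref{cor:curves}, $p\notin S$.

(b) Suppose $p\in S$, and let $K$ be the intersection of $S$ with a small closed ambient ball centred at $p$. Since $S\subset\{q\colon\K_q\ne0\}$, the projections of $K$ to the coordinate axes have area zero. By the Hartogs--Rosenthal theorem, $-|z-p|^2$ is a uniform limit on $K$ of functions $\real g$ with $g$ holomorphic near $K$. For a good approximation and small $\varepsilon>0$, the strictly plurisubharmonic function $\real g+\varepsilon|z|^2$ attains its maximum over $K$ in the open ball. This is impossible.

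(c) If the compact set $S$ were nonempty, $|z|^2$ would attain a maximum on it.
\end{proof}

\section{An Example}\label{sec:example}

We prove Theorem \ref{thm:ex}. Fix $k\ge2$. We construct a diffeomorphism of class $C^k$ and an infinitesimal automorphism of class $C^{k-1}$. In this section $n$ is a running index, and the coordinates of $\C^3$ are $(z,w)=(z_1,z_2,w)$, with $t=\real w$.

\subsection*{A Wermer set}
Let $(b_n)_{n\ge1}$ be dense in the punctured unit disc, and put $r_n=\min(|b_n|/2,1/n)$. Starting from $P_0=z_2$ and $\varepsilon_0=1/8$, define
\[ c_n=\varepsilon_{n-1}^2/16,\qquad P_n=P_{n-1}^2-c_n(z_1-b_n),\qquad\varepsilon_n=\min\bigl(c_nr_n/2,\ n^{-2^n}\bigr). \]
If $|z_1|\le1$ and $|P_n|\le2\varepsilon_n$, then $|P_{n-1}|^2\le3c_n$. By induction,
\begin{equation}\label{e:nest}
|z_1|\le1,\ |P_n|\le2\varepsilon_n\quad\Longrightarrow\quad|P_i|\le\varepsilon_i/2\ \text{ for all }i<n .
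\end{equation}
So the compact sets $K_n=\{|z_1|\le1,\ |P_n|\le\varepsilon_n\}$ decrease. Each of them meets $\{z_1=0\}$, so $K=\bigcap K_n$ contains a point $z^0=(0,\zeta)$ with $|\zeta|\le1/16$. No $P_{n-1}$ vanishes at $z^0$, since otherwise $|P_n(z^0)|=c_n|b_n|>\varepsilon_n$. Therefore $\partial P_n/\partial z_2=2^nP_0\cdots P_{n-1}$ does not vanish at $z^0$.

The set $K$ contains no complex curve. Suppose first that it contains a holomorphic graph over a disc in the $z_1$-plane. Choose $n$ such that this disc contains $\{|z_1-b_n|\le r_n\}$. Since $\varepsilon_n<c_nr_n$, Rouch\'e's theorem shows that the restriction of $P_{n-1}^2$ to the graph has exactly one zero in $\{|z_1-b_n|<r_n\}$, counted with multiplicity. This is absurd for a square. Suppose next that $K$ contains a disc of radius $r$ on which $z_1$ is constant. As $P_n$ is monic of degree $2^n$ in $z_2$, we get $r^{2^n}\le\varepsilon_n\le n^{-2^n}$ for all $n$, so $r=0$.

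\subsection*{The hypersurface}
Let $\gamma$ be a smooth function with $\gamma=0$ on $(-\infty,1]$ and $\gamma''>0$ on $(1,\infty)$. With constants $\delta_n>0$ to be chosen, put
\[ \varphi_n=\delta_n\gamma(|P_n|^2/\varepsilon_n^2),\qquad\Phi_n=\varphi_1+\dots+\varphi_n,\qquad\Phi=\sum_{n\ge1}\varphi_n . \]
Let $U_n$ be the bidisc of radius $\frac12+2^{-n-1}$ and $U$ the bidisc of radius $\frac12$. If the $\delta_n$ are small enough, $\Phi$ is smooth, plurisubharmonic and nonnegative on $U_0$, and it vanishes exactly on $K\cap U_0$. Thus
\[ M=\{(z,w)\colon z\in U,\ |t|<1,\ \imag w=\Phi(z)\} \]
is smooth and pseudoconvex.

Along a complex curve in $M$, the map $z$ is nonconstant and $\Phi$ is harmonic. Hence each of the subharmonic functions $\varphi_n$ is harmonic along the curve. Near a point of the curve with $z\notin K$, this forces $P_n$ to be constant for all large $n$. By the recursion $z_1$ is then constant, and so is $z_2$. So the curve projects into $K$, which is impossible. Therefore $M$ contains no complex curve.

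\subsection*{The map}
Let $Q=\{|t|\le1,\ 0\le\imag w\le1\}$. With $\tau_n>\tau_{n-1}$ to be chosen, and $\tau_0=1$, put
\[ A_n=\frac{\partial P_n}{\partial z_2}\frac{\partial}{\partial z_1}-\frac{\partial P_n}{\partial z_1}\frac{\partial}{\partial z_2},\qquad s_n(w)=\tau_n^{-k-1/2}e^{i\tau_nw},\qquad G_n(z,w)=\bigl(\exp(s_n(w)A_n)z,\ w\bigr). \]
For large $\tau_n$, the map $G_n$ is holomorphic near $\bar U_n\times Q$ and sends this set into $U_{n-1}\times Q$. It preserves $P_n$, and it tends to the identity in $C^k(\bar U_n\times Q)$ as $\tau_n\to\infty$. Put $F_0=\mathrm{id}$, $F_n=F_{n-1}\circ G_n$, and $M_n=\{\imag w=\Phi_n(z)\}$, with $\Phi_0=0$.

Fix a small constant $\epsilon>0$. We choose first $\delta_n$ and then $\tau_n$ so that the following conditions hold.
\begin{enumerate}
\item[(i)] $\|\varphi_n\|_{C^n(\bar U_0)}\le\epsilon2^{-n}$ and $\|F_n-F_{n-1}\|_{C^k(\bar U_n\times Q)}\le\epsilon2^{-n}\tau_{n-1}^{-k-1}$.
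\item[(ii)] $\|\Phi_n'-\Phi_{n-1}'\|_{C^n(E)}\le2^{-n}$, where $E=\{|z_1|,|z_2|\le\frac14,\ |t|\le1\}$ and $\imag w=\Phi_n'(z,t)$ is the equation of $F_n(M_n)$ over $E$.
\item[(iii)] The difference of order $k+1$ and step $\pi/\tau_n$ of $t\mapsto F_n(z^0,t)$ at $t=0$ has norm at least $n\tau_n^{-k-1}$.
\end{enumerate}
Condition (i) is clearly attainable. It keeps $F_n$ close to the identity and $\Phi_n$ close to zero in $C^1$, so that $\Phi_n'$ is well defined and smooth.

For (ii), let $\mu$ be a smooth function of $|P_n|$ with values in $[0,1]$, equal to $0$ where $|P_n|\le\frac43\varepsilon_n$ and to $1$ where $|P_n|\ge\frac53\varepsilon_n$. Since $P_n$ is constant along the flow of $A_n$, we have $G_n=G_n'\circ G_n''$, where $G_n'$ and $G_n''$ are defined like $G_n$ but with the times $\mu s_n$ and $(1-\mu)s_n$.

The map $G_n''$ preserves $M_n$. Indeed, it is the identity where $|P_n|\ge\frac53\varepsilon_n$. Where $|P_n|<2\varepsilon_n$, we have $\Phi_n=\varphi_n$ by \eqref{e:nest}, and this is a function of $P_n$.

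On $M_n\cap\supp\mu$ we have $\imag w\ge\delta_n\gamma(16/9)>0$. There $s_n$ and all its derivatives tend to zero as $\tau_n\to\infty$. So $G_n'|_{M_n}$ tends to the inclusion in $C^\infty$, and $F_n(M_n)=F_{n-1}(G'_n(M_n))$ tends to $F_{n-1}(M_n)$ in $C^\infty$ over $E$. The latter tends to $F_{n-1}(M_{n-1})$ as $\delta_n\to0$. Hence (ii) is attainable.

For (iii), note that for real $t$,
\[ F_n(z^0,t)=F_{n-1}(z^0,t)+s_n(t)\,(A_nF_{n-1})(z^0,t)+O(\tau_n^{-2k-1}). \]
Here $(A_nF_{n-1})(z^0,0)\ne0$, because $A_n(z^0)\neq0$ and $F_{n-1}$ is locally biholomorphic. Also $s_n(l\pi/\tau_n)=(-1)^l\tau_n^{-k-1/2}$ for integers $l$. The difference of the first term is $O(\tau_n^{-k-1})$, while that of the second has exact order $\tau_n^{-k-1/2}$. So (iii) holds for large $\tau_n$.

\subsection*{Conclusion}
By (i), $F_n$ converges in $C^k(\bar U\times Q)$ to a map $F$ which is $C^1$-close to the identity and whose restriction $f$ to $M$ is CR. By (ii), the part $M'$ of $f(M)$ lying over the interior of $E$ is the graph of the smooth function $\lim\Phi_n'$. It is pseudoconvex, being a $C^\infty$ limit of pseudoconvex hypersurfaces. Replace $M$ by $f^{-1}(M')$. Then $f\colon M\to M'$ is a CR diffeomorphism of class $C^k$, and $M'$ contains no complex curve because $M$ contains none.

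Since $\Phi(z^0)=0$, the segment $\{(z^0,t)\colon|t|<1\}$ lies in $M$. By (i), $|F-F_n|\le\tau_n^{-k-1}$ on it. So (iii) shows that $t\mapsto f(z^0,t)$ is not of class $C^{k+1}$ near $0$, and $f$ is not smooth.

Finally, $\partial/\partial t$ is an infinitesimal CR automorphism of $M$. Hence $X=f_*(\partial/\partial t)$ is an infinitesimal CR automorphism of $M'$ of class $C^{k-1}$. It is not smooth, because its integral curve $t\mapsto f(z^0,t)$ is not. \qed

\end{document}
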